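\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\renewcommand{\bold}[1]{\medskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\ital}[1]{\medskip\noindent{\em #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hspace{.2cm}$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\half}{{\mathbb H}}
\newcommand{\ball}{{\mathbb B}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\collar}{\operatorname{collar}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

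\title{\bf On the dimension of the set of\\ geometrically infinite Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent By the density theorem, every finitely generated Kleinian group is a limit of geometrically finite ones. We prove that the geometrically infinite groups in any deformation space form a set of less than full Hausdorff dimension, with a gap that depends only on the Euler characteristic. In particular, almost every Kleinian group is geometrically finite. Cusps and compressible ends are allowed. The same bound holds for the Bers boundary of the Teichm\"uller space of a closed surface.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

Bers, Sullivan and Thurston conjectured that the geometrically finite Kleinian groups are dense among the finitely generated ones. Building on \cite{Br}, Brock and Bromberg proved this for groups with no cusps and incompressible ends \cite{BB}. Tameness \cite{Ag,CG} and the ending lamination theorem \cite{Mi,BCM} then led to the full conjecture.

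\begin{theorem}[Namazi--Souto \cite{NS}, Ohshika \cite{Oh}]
Every finitely generated Kleinian group is an algebraic limit of geometrically finite groups.
\label{density}
\end{theorem}

Thus the geometrically infinite groups are nowhere dense in their deformation space. This does not say that they are rare: the boundary of an open set can have positive measure. We show that they are rare in a strong sense.

Kleinian groups will be torsion-free and non-abelian. Let $(N,P)$ be a pared 3-manifold, where $P\subset\partial N$ consists of tori and of $a\ge0$ annuli. Let $X(N,P)$ be the variety of $\PSL_2(\cx)$-characters of $\pi_1(N)$ for which loops in $P$ have trace $\pm2$, and let $AH(N,P)$ be its discrete faithful locus. Along this locus $X(N,P)$ has complex dimension
$$D=-3\chi(N)-a,$$
which we assume is positive. Our main theorem is as follows.

\begin{theorem}
There is an $\epsilon>0$, depending only on $\chi(N)$, such that the representations in $AH(N,P)$ that are geometrically infinite, or that have a parabolic not coming from $P$, form a set of Hausdorff dimension at most $2D-\epsilon$.
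\label{main}
\end{theorem}

By theorems of Marden and Sullivan \cite{Ma,Su}, this set is the boundary of $AH(N,P)$. So the boundaries of Schottky space and of quasi-Fuchsian space have less than full dimension, and the boundaries of the Maskit slice of the punctured torus and of the Riley slice have dimension less than $2$. Together with Theorem~\ref{density}, we obtain a measure-theoretic form of density.

\begin{cor}
In any neighborhood of any point of $AH(N,P)$, the discrete faithful representations have positive Lebesgue measure, and almost all of them are geometrically finite.
\end{cor}

Bers' original conjecture concerned his embedding of Teichm\"uller space in a space of quadratic differentials \cite{Be}. The proof applies to each such embedding.

\begin{theorem}
For every closed Riemann surface of genus $g\ge2$, the boundary of its Bers slice in $\cx^{3g-3}$ has Hausdorff dimension at most $6g-6-\epsilon$, where $\epsilon>0$ depends only on $g$.
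\label{bers}
\end{theorem}

\bold{Earlier work.} Much is known about the topology of these boundaries. For example, cusps are dense in a Bers boundary \cite{Mc1}, and the Bers boundary of a punctured torus is a Jordan curve \cite{Mi0}. The pluriharmonic measure on a Bers boundary has also been identified \cite{Miy}. We know of no earlier proof that any of these boundaries has Lebesgue measure zero.

Our analytic input is the Weitzenb\"ock formula behind the work of Hodgson and Kerckhoff \cite{HK} and the inflexibility theorem of Brock and Bromberg \cite{BB2}, which extends McMullen's \cite{Mc2}. Inflexibility says that deformations decay as one moves into the convex core. We need a sharper statement in the other direction, which accounts for every subsurface and for the twisting about every short geodesic. From dynamics we borrow Pliss' selection of good times \cite{Pl} and the mean porosity of Koskela and Rohde \cite{KR}.

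\bold{Scheme of the proof.} Fix a geometrically infinite point $x$ of the deformation space and a degenerate end of its manifold.

\ital{I. Blocks.} The end is a stack of standard blocks and solid tori. Adding the $j$th block closes up one solid torus, with core of complex length $2\pi i/\omega_j$. We give this step the cost $\kappa_j=\log(3+|\omega_j|)$.

\ital{II. Flexibility.} At step $j$ there is an infinitesimal deformation whose size on the new block is at least a definite multiple of $|\omega_j|$ times its size on all earlier blocks. Taking determinants, the derivatives of the local traces grow exponentially in the total cost.

\ital{III. Scales.} Let $r_j$ be the radius of the ball about $x$ on which the first $j$ blocks hardly change. We show that $\log(1/r_n)$ is comparable to $\kappa_1+\dots+\kappa_n$.

\ital{IV. Holes and strips.} If steps of bounded cost account for enough of this decay, then at a definite proportion of scales there is a ball of comparable size near $x$ that contains no discrete faithful representation. Otherwise, at a definite proportion of scales $x$ lies very near a real hypersurface $\Im\omega_j=0$.

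\ital{V. Conclusion.} A second determinant estimate shows that there are few such hypersurfaces at most scales. Either alternative then lowers the dimension.

\bigskip
We do not give a new proof of Theorem~\ref{density}; indeed we use its strong form to treat compressible ends. Nor do we determine the best $\epsilon$. It is at most $1$, since the boundary of $AH(N,P)$ separates its interior from its complement.

\section{Preliminaries}

Let $G$ be a finitely generated group isomorphic to a Kleinian group. A constant is {\em uniform} if it depends only on $\chi(G)$ and on the dimension $D$ of the parameter space. The letters $c,C$ denote positive uniform constants that may change from line to line. The words {\em bounded} and {\em definite} and the symbols $\asymp$ and $O(1)$ refer to uniform constants. A constant $C_x$ may also depend on the family and the parameter $x$.

\bold{Ends.} Let $M$ be a hyperbolic 3-manifold with fundamental group $G$. By tameness, the complement of standard cusp neighborhoods has a bounded number of ends, each of the form $S\times[0,\infty)$ with $S$ compact and $|\chi(S)|\le2|\chi(G)|$. Each is geometrically finite or degenerate \cite{Ca1}, and $M$ is geometrically infinite if some end is degenerate. Only finitely many closed geodesics below a given length lie outside the degenerate ends.

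\bold{Twisted forms.} Let $\g$ be the flat bundle of local Killing fields on $M$, with fiber $\mathfrak{sl}_2(\cx)$. It has a canonical Hermitian metric, and a parallel bilinear trace form $\langle\ ,\ \rangle$. Infinitesimal deformations of the holonomy are classes in $H^1(M;\g)$. We use the following form of \cite[Thm.~8.44]{Ka}.

\begin{theorem}[Kapovich]
Let $\rho$ be a discrete faithful representation of $G$ with $a$ rank-one cusps. The characters for which all parabolics of $\rho$ have trace $\pm2$ form, near $\rho$, a complex manifold of dimension $-3\chi(G)-a$. Its tangent space consists of the classes in $H^1(M;\g)$ along which these traces are stationary.
\label{smooth}
\end{theorem}

Forms will be $\g$-valued and locally $L^2$, with $d$ taken in the sense of distributions. For a closed compactly supported 2-form $\zeta$ and a class $v$, we write $\zeta\cdot v=\int_M\langle\zeta\wedge v\rangle$.

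\begin{lem}
Every closed compactly supported 2-form $\zeta$ has a primitive $\eta$ with $\|\eta\|_{L^2}\le C\|\zeta\|_{L^2}$. For two such pairs, $\int\langle\zeta\wedge\eta'\rangle=\int\langle\zeta'\wedge\eta\rangle$.
\label{primitive}
\end{lem}

\bold{Proof:} By the formula of Matsushima and Murakami \cite{MM}, the Laplacian $\Delta$ on compactly supported $\g$-valued forms of degree $1$ or $2$ is bounded below by a universal positive constant (see \cite{HK,MP}). As $M$ is complete, $\Delta$ is invertible on $L^2$, and we take $\eta=d^*\Delta^{-1}\zeta$. The symmetry is Stokes' theorem for the integrable form $\langle\eta\wedge\eta'\rangle$ on a complete manifold. \qed

\bold{Families.} Let $\rho_\lambda\colon G\to\SL_2(\cx)$ depend holomorphically on $\lambda$ in an open subset of $\cx^D$. Let $\calD$ be the set of $\lambda$ for which $\rho_\lambda$ is discrete and faithful in $\PSL_2(\cx)$.

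\begin{defn}
A parameter $x\in\calD$ is {\em admissible} if its manifold $M$ is geometrically infinite, and the derivative of the family at $x$ identifies $\cx^D$ with a subspace $T\subset H^1(M;\g)$ having the following property: $T$ contains every class represented by a closed form that is $L^2$ outside a finite-radius neighborhood of the degenerate ends.
\end{defn}

Both theorems of the introduction will follow from this one.

\begin{theorem}
There is a uniform $\epsilon>0$ such that the admissible parameters have Hausdorff dimension at most $2D-\epsilon$.
\label{family}
\end{theorem}

\section{Blocks in degenerate ends}

In this section we describe the structure we need on a degenerate end.

\bold{Stacking blocks.} Let $\Pi_0,\Pi_1,\dots$ be pants decompositions of $S$. Suppose that $\Pi_j$ comes from $\Pi_{j-1}$ by an elementary move, which replaces $\alpha_j$ by $\beta_j$ in a one-holed torus or four-holed sphere $W_j$. We say $\alpha_j$ {\em dies} and $\beta_j$ is {\em born} at step $j$, and we assume that every curve eventually dies. Pairs of pants, taken in the complement of standard collars, are likewise born and die.

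Away from a compact set, $S\times[0,\infty)$ is tiled by
\begin{itemize}
\item the {\em slabs} $W_j\times[j-\frac34,j-\frac14]$;
\item a {\em tube} $\collar(\gamma)\times[i-\frac14,j-\frac34]$ for each curve $\gamma$ born at step $i$ that next dies at step $j$;
\item a {\em leg} $Y\times[i-\frac14,j-\frac34]$ for each such pair of pants $Y$.
\end{itemize}
Cut each leg at mid-height along a {\em gluing pants}. The {\em block} $B_j$ is the $j$th slab together with the adjacent half-legs. After rescaling the legs there are two standard blocks. The boundary of a tube is a cyclic chain of annuli lying on blocks, and each block has at most six such annuli.

\begin{defn}
A {\em block decomposition} of a degenerate end $E$ is such a sequence, together with a proper locally bi-Lipschitz embedding of $S\times[0,\infty)$ in $M$ at finite Hausdorff distance from $E$, such that for all large $j$:
\begin{enumerate}
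\item[(B1)] $B_j$ is uniformly bi-Lipschitz to a standard block, by a map respecting the product structure of the slab. Its gluing pants have non-abelian image in $G$, and $\alpha_j,\beta_j$ are loxodromic.
\item[(B2)] If $\beta_j$ has length less than $\epsilon_1$, then it is primitive, its tube contains the $\epsilon_0$-Margulis tube about its geodesic, and this geodesic is homotopic to $\beta_j$ within the tube.
\end{enumerate}
We also require that all but finitely many primitive geodesics in $E$ of length less than $\epsilon_1$ arise in this way. Here $\epsilon_0>\epsilon_1>0$ are uniform.
\end{defn}

We call curves of length less than $\epsilon_1$ {\em short}, and we decrease $\epsilon_1$ when convenient.

\begin{theorem}
Every degenerate end has a block decomposition.
\label{blocks}
\end{theorem}

For incompressible ends this is a restatement of \cite{Mi,BCM}. The reduction by drilling in Case II below is due to Brock, Bromberg and Souto, and is sketched in \cite[Appendix]{Mj}; see also \cite{Bo} for models of compressible ends. We give an argument that allows cusps and keeps the constants uniform.

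\bold{Proof:} A bounded loop far out in $E$ that is trivial or parabolic in $M$ is trivial or peripheral by a homotopy of bounded diameter, and hence is so in $S$. Thus the second sentence of (B1) follows from the first.

\ital{Case I: $S$ is incompressible.} The end lifts isometrically to the cover with fundamental group $\pi_1(S)$. The Bilipschitz Model Theorem \cite{BCM} gives a uniformly bi-Lipschitz homeomorphism from Minsky's model onto the augmented convex core of this cover. Every sufficiently short primitive geodesic has as its Margulis tube the image of a model tube. Far out in a degenerate end the model is a stack as above, with $\Pi_j$ read from a resolution of the hierarchy \cite[\S8]{Mi}.

\ital{Case II: short simple curves exit $E$.} The drilling theorem \cite[Thm.~6.2]{BB} gives a universal $\ell_0$, which we take below the Margulis constant, with the following property. If $\gamma$ is a geodesic of length less than $\ell_0$ in a geometrically finite manifold $M$ without rank-one cusps, then the complement of a standard tube about $\gamma$ is $2$-bi-Lipschitz to the complement of a cusp in a complete hyperbolic structure on $M\setminus\gamma$. The same then holds for every $M$ with finitely generated fundamental group, by passing to a geometric limit. Indeed $M$ is a strong limit of geometrically finite manifolds \cite[\S12]{NS}, and their rank-one cusps can be opened by a small deformation \cite{Ab,Oh2}.

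Suppose there are simple curves on $S$, homotopic in $E$ to geodesics of length less than $\ell_0$ that exit $E$. They converge to the ending lamination, which fills $S$ and is not contained in a Hausdorff limit of meridians \cite{Ca1,NS}. So we may choose one of them, $\alpha$, that meets every meridian. Let $\gamma$ be its geodesic, and let $\Sigma$ be a level surface beyond $\gamma$.

We claim that every compressing disk for $\Sigma$ meets $\gamma$. Lift the disk to the universal cover. Its boundary is an essential simple curve on a planar cover $\widehat\Sigma$ of $\Sigma$, and so is nonzero in $H_1(\widehat\Sigma)$. The lifts of $\alpha$ are lines that cut $\widehat\Sigma$ into simply connected pieces, so intersection numbers with these lines detect $H_1(\widehat\Sigma)$. Thus the lifted disk has nonzero intersection number with one of the lines, pushed slightly inward. That line is properly homotopic, missing the preimage of $\Sigma$, to a lift of $\gamma$. The claim follows.

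Hence $E$ becomes an incompressible degenerate end of $M\setminus\gamma$. Apply Case I there, and transfer the decomposition by the $2$-bi-Lipschitz map, decreasing $\epsilon_0$ and $\epsilon_1$.

\ital{Case III: there are no such curves.} By the filling theorem \cite{Ca2}, every point far out in $E$ lies on a simplicial hyperbolic surface homotopic to $S$ within the end and its cusps. These surfaces have bounded area. Far out they have no essential non-peripheral loop shorter than $\ell_0$, since the nearest such loops would put us in Case II. So they have bounded diameter outside the cusps, and the end is uniformly thick far out. Each of them meets a fixed minimizing ray going out $E$, so the end lies in a bounded neighborhood of this ray.

Triangulate the end by uniformly bi-Lipschitz simplices. Up to bounded homotopy, there are boundedly many combinatorial possibilities for one of our surfaces together with a neighborhood of it. By \cite[Cor.~6.18]{Ga}, the neighborhood contains an embedded surface in the same relative homology class and of no greater Thurston complexity; choose one for each possibility. In $S\times[0,\infty)$ such a surface has a component isotopic to a level surface.

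We thus obtain disjoint level surfaces of bounded combinatorial size, spaced a bounded distance apart along the ray. They cut the end into product regions of boundedly many combinatorial types. Choose a pants decomposition on each type of surface. For each type of region, join the two boundary decompositions by elementary moves that remove every curve, and subdivide the region accordingly. This gives (B1), and (B2) is vacuous for small $\epsilon_1$. \qed

\bold{Conventions.} From now until the end of section~\ref{section:holes}, fix an admissible parameter $x$, its manifold $M$, and a block decomposition of one degenerate end. Discard the finitely many blocks for which (B1) or (B2) fails. Renumber the rest, starting from a negative index, so that for $j\ge1$ the tube of $\alpha_j$ meets only blocks that remain. Fix a compact core of $M$ disjoint from the decomposed ends.

\bold{Local traces.} Each standard block has a base point and free generators for its fundamental group. The base point of $B_j$ has definite injectivity radius. After lifting it to the origin, the holonomy of $B_j$ lies in a fixed compact set $\calK$ of representations: those with bounded generators, with discrete torsion-free image, with definite injectivity radius at the origin, and with each gluing pants non-abelian, hence non-elementary.

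Let $\Phi_j(\lambda)$ be the vector of $\rho_\lambda$-traces of the products of at most three generators of $\pi_1(B_j)$. These traces embed the character variety, and at irreducible representations the projection to that variety is a submersion whose fibers are conjugacy classes. Compactness of $\calK$ therefore gives two facts.
\begin{enumerate}
\item[(T1)] If $|\Phi_j(\lambda)-\Phi_j(x)|\le c$, then $\rho_\lambda|_{\pi_1(B_j)}$ can be conjugated, holomorphically in $\lambda$, so that its generators are within $C|\Phi_j(\lambda)-\Phi_j(x)|$ of their values at $x$. We call this the {\em normalization} of $B_j$.
\item[(T2)] For $v\in H^1(M;\g)$, the derivative $|d\Phi_j(v)|$ is comparable to the infimum of the $L^2$-norms of closed forms on $B_j$ that represent $v|_{B_j}$.
\end{enumerate}

\bold{Tubes.} For a loxodromic $\gamma$ let $\ell_\gamma$ be its complex length, with $\Re\ell_\gamma>0$ and $|\Im\ell_\gamma|\le\pi$, and put $\omega_\gamma=2\pi i/\ell_\gamma$. Let $X_\gamma$ be the Killing field with this translation and rotation whose time-one map is $\gamma$. For $j\ge1$ let $h_j$ be the number of annuli in the boundary of the tube of $\alpha_j$. We write
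$$\omega_j=\omega_{\alpha_j},\qquad \kappa_j=\log(3+|\omega_j|),\qquad T_n=\sum_{j=1}^n\kappa_j\ \ge n.$$
Note that $\sum_{j=1}^nh_j\le 6n+C_x$.

\begin{lem}
We have $\Im\omega_j\asymp h_j$. In particular $|\omega_j|\ge c$, and short curves have small complex length.
\label{area}
\end{lem}

\bold{Proof:} Put $\ell=\ell_{\alpha_j}$, and lift the tube $U$ to $\half^3/\langle\alpha_j\rangle$. A point at distance $R$ from the axis is moved by $\alpha_j$ a distance $t$ with
$$\sinh^2(t/2)=\sinh^2(\Re\ell/2)+|\sinh(\ell/2)|^2\sinh^2R.$$
So if $t\asymp1$ and $t\ge2\Re\ell$, the points moved at most $t$ have volume comparable to $\Re\ell/|\ell|^2=\Im\omega_j/2\pi$. Next to each annulus of $\partial U$ is a piece of a block of definite volume, and these pieces are disjoint and are moved a bounded distance. Thus $h_j\le C\Im\omega_j$.

If $\alpha_j$ is not short then $|\omega_j|\le C$. If it is short then $U$ contains its Margulis tube, so $\Im\omega_j\le C\operatorname{vol}U$. The distance to the axis has Laplacian at least $2$, so $2\operatorname{vol}U\le\operatorname{area}\partial U\le Ch_j$. \qed

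\section{Infinitesimal flexibility}

In this section we construct deformations that are concentrated on a given block.

\bold{Two deformations.} Fix $j\ge1$ and $\gamma\in\{\alpha_j,\beta_j\}$. Regard $X_\gamma$ as a parallel section of $\g$ over $\collar(\gamma)\times[0,\infty)$. Let $\psi$ rise from $0$ to $1$ across the collar, and put $a=d\psi\otimes X_\gamma$. The pants of $W_j\setminus\gamma$ have no parallel sections, so by the Mayer--Vietoris sequence $a$ is nonzero in $H^1(W_j;\g)$. By Poincar\'e duality there is a closed 1-form $b$, compactly supported in the interior of $W_j$, with
$$\int_{W_j}\langle a\wedge b\rangle=1.$$
By compactness of $\calK$ we may take $a$ and $b$ bounded on the slab. Extend them upward by parallel transport.

Let $\phi_a$ and $\phi_b$ be functions of the height that rise from $0$ to $1$ with bounded slope. We let $\phi_a$ rise in the half of the slab next to the tube of $\gamma$, and $\phi_b$ in the other half. Put
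$$\theta_a=\phi_aa,\qquad\zeta_a=d\theta_a,\qquad v_a=[\theta_a-\eta_a],$$
where $\eta_a$ is the primitive of $\zeta_a$ from Lemma~\ref{primitive}. Define $\theta_b,\zeta_b,\eta_b,v_b$ in the same way. The forms $\zeta_a,\zeta_b$ are bounded and supported in the slab. The classes $v_a,v_b$ lie in $T$, by admissibility. Since $\theta_a,\theta_b$ are supported in $W_j\times[j-\frac34,\infty)$, they vanish on the compact core, on the blocks $B_i$ with $i<j$, and on the tubes of curves born before step $j$.

Suppose $\gamma$ is short. Let $\zeta_\gamma$ be $X_\gamma$ times a rotationally symmetric Thom form for its geodesic, supported in the tube of radius one. There $|X_\gamma|\le C|\ell_\gamma|$, so
\begin{equation}
\|\zeta_\gamma\|_{L^2}\le C|\ell_\gamma|,\qquad \zeta_\gamma\cdot v=\pm\tfrac12\,\ell_\gamma\,d\ell_\gamma(v).
\label{thom}
\end{equation}
Let $V$ be the open solid torus formed by the tube of $\gamma$ and the part of $\collar(\gamma)\times\reals$ in the adjacent half of the slab. By (B2), both $\zeta_a$ and $\zeta_\gamma$ are $X_\gamma$ times a scalar form dual to the core of $V$. Choosing the orientation suitably,
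\begin{equation}
\zeta_\gamma-\zeta_a\ \text{ has a primitive with compact support in }V.
\label{push}
\end{equation}

\bold{Growth of determinants.} For $v\in T$, let $H_0(v)$ be the infimum of the squared $L^2$-norms of its representatives on the compact core. This is a positive definite Hermitian form. Put $H_n=H_0+\sum_{j=1}^n|d\Phi_j|^2$. We will use the following observation twice: if $H'\ge H$ are positive Hermitian forms and $H'(v)\ge tH(v)$ for some $v\ne0$, then $\det H'\ge t\det H$.

\begin{prop}
We have $\log(\det H_n/\det H_0)\ge c\,T_n$.
\label{growth}
\end{prop}

\bold{Proof:} Since $|\omega_j|\ge c$, it suffices to find for each $j$ a nonzero $v\in T$ with
\begin{equation}
|d\Phi_j(v)|^2\ge c\,|\omega_j|^2H_{j-1}(v).
\label{gain}
\end{equation}
Take $\gamma=\alpha_j$, so that $\phi_a$ rises below $\phi_b$. Then $\zeta_a\wedge\theta_b=0$, while $\int\langle\zeta_b\wedge\theta_a\rangle=\pm1$. The symmetry in Lemma~\ref{primitive} gives
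\begin{equation}
\zeta_b\cdot v_a-\zeta_a\cdot v_b=\pm1.
\label{link}
\end{equation}
The core and the earlier blocks have disjoint interiors, and on them $v_a$ and $v_b$ are represented by $-\eta_a$ and $-\eta_b$. So by (T2),
$$H_{j-1}(v_a)\le C\|\zeta_a\|^2_{L^2},\qquad H_{j-1}(v_b)\le C.$$

If $\alpha_j$ is not short, then $|\omega_j|\le C$. One of the terms in (\ref{link}) has modulus at least $1/2$, so by (T2) one of $|d\Phi_j(v_a)|$ and $|d\Phi_j(v_b)|$ is at least $c$. This gives (\ref{gain}).

If $\alpha_j$ is short, use (\ref{push}) to alter $\theta_a$ within $V$ so that $\zeta_a=\zeta_\gamma$. The set $V$ misses the core, the earlier blocks and the support of $\theta_b$, so all the statements above remain true. Now
$$|\zeta_a\cdot v_b|=\Big|\int\langle\zeta_\gamma\wedge\eta_b\rangle\Big|\le C|\ell_\gamma|\le\tfrac12.$$
Hence $|\zeta_b\cdot v_a|\ge1/2$ and $|d\Phi_j(v_a)|\ge c$. As $H_{j-1}(v_a)\le C|\ell_\gamma|^2$, the class $v_a$ satisfies (\ref{gain}). \qed

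The same construction, made at the birth of a curve, shows that few short geodesics have slowly varying length.

\begin{prop}
For $s\ge0$, let $\mathcal S$ be the set of short primitive geodesics $\gamma$ in $M$ for which $|d\ell_\gamma|\le e^s$ at $x$, in the Euclidean norm of $\cx^D$. Then
$$\sum_{\gamma\in\mathcal S}\log|\omega_\gamma|\le Cs+C_x.$$
\label{count}
\end{prop}

\bold{Proof:} There are boundedly many degenerate ends, and we may ignore finitely many geodesics. So it suffices to bound the sum $\Sigma$ over a finite set of curves of $\mathcal S$ of the form $\beta_j$ in one end. Starting from $H_0$, add the forms $|d\ell_\gamma|^2$ in order of birth.

Take $\gamma=\beta_j$ in the construction. Now $\phi_b$ rises below $\phi_a$, and $\theta_b$ is closed on $V$. By (\ref{push}),
$$\int\langle\zeta_\gamma\wedge\theta_b\rangle=\int\langle\zeta_a\wedge\theta_b\rangle=\pm1.$$
So $|\zeta_\gamma\cdot v_b|\ge1-C|\ell_\gamma|$, and $|d\ell_\gamma(v_b)|\ge c|\omega_\gamma|$ by (\ref{thom}). For a curve $\gamma'$ born earlier, $\theta_b$ vanishes on its tube, and (\ref{thom}) bounds $|d\ell_{\gamma'}(v_b)|$ by $C$ times the $L^2$-norm of $\eta_b$ on that tube. The tubes are disjoint, so the form built so far is at most $C$ on $v_b$.

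Adding $|d\ell_\gamma|^2$ therefore multiplies the determinant by at least $c|\omega_\gamma|^2$, and $c|\omega_\gamma|^2\ge|\omega_\gamma|\ge e$ for small $\epsilon_1$. There are at most $\Sigma$ curves, so
$$\Sigma\le D\log\big(C_x(1+\Sigma e^{2s})\big).$$
It follows that $\Sigma\le4Ds+C_x$. \qed

\section{The scales of a degenerate end}

We now pass from infinitesimal deformations to actual ones. Write $\ball(x,r)$ for a closed ball in $\cx^D$, and put $t_j(\lambda)=\tr\rho_\lambda(\alpha_j)$. On the disk of radius $c|\omega_j|^{-2}$ about $t_j(x)$, the number $2\pi i/\ell$ is a holomorphic function of the trace $\pm2\cosh(\ell/2)$. While $t_j(\lambda)$ is in this disk we denote its value by $\omega_j(\lambda)$, and we have
\begin{equation}
|\omega_j(\lambda)-\omega_j|\asymp|\omega_j|^3\,|t_j(\lambda)-t_j(x)|.
\label{omega}
\end{equation}
Without an argument, $\omega_j$ always means the value at $x$.

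Fix a small uniform $\delta>0$, and a ball about $x$ in the domain of the family. Let $r_j$ be the largest radius, at most that of this ball, such that
\begin{equation}
|\Phi_i(\lambda)-\Phi_i(x)|\le\delta\quad\text{and}\quad|\omega_i|^3\,|t_i(\lambda)-t_i(x)|\le\delta
\label{radius}
\end{equation}
for all $i\le j$ and all $\lambda\in\ball(x,r_j)$. Define the {\em drop} at step $j\ge1$ to be
$$\Delta_j=\log(r_{j-1}/r_j)\ge0.$$

\begin{lem}
For $j\ge1$ and $\lambda\in\ball(x,r_{j-1})$ put
$$e(\lambda)=h_j\,\frac{|\lambda-x|}{r_{j-1}}+|\omega_j|^3\,|t_j(\lambda)-t_j(x)|.$$
If $e(\lambda)\le c$, then $|\Phi_j(\lambda)-\Phi_j(x)|\le Ce(\lambda)$. Moreover, a bounded arc across the annulus that $B_j$ shares with the tube of $\alpha_j$ is homotopic, fixing its endpoints, to a path of length at most $C|\omega_j|$ in the earlier blocks.
\label{step}
\end{lem}

\bold{Proof:} Write $\alpha,h,\omega$ for $\alpha_j,h_j,\omega_j$, and put $e_1=|\lambda-x|/r_{j-1}$. By (T1) and the Schwarz lemma, each earlier block has normalized generators within $Ce_1$ of their values at $x$. The field $X_\alpha$ extends to a holomorphic logarithm $X_\lambda$ of $\rho_\lambda(\alpha)$ in $\PSL_2(\cx)$. This is true even where $\rho_\lambda(\alpha)$ is parabolic, because $\ell^2$ is a holomorphic function of the trace there.

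\ital{Going around the tube.} Lift the tube of $\alpha$ to $\half^3$. Its boundary is a cycle of $h$ strips, separated by lines that lie on lifts $Y_1,\dots,Y_h$ of gluing pants. We number them so that $Y_i$ and $Y_{i+1}$ lie on a lift of an earlier block for $i<h$, while $Y_h$ and $Y_1$ lie on a lift of $B_j$. Choose a point $y_i$ on the $i$th line, with $y_{i+1}$ a bounded distance from $y_i$. For some integer $k$, the point $\alpha^{-k}y_h$ is a bounded distance from $y_1$ across the last strip.

By compactness of $\calK$, the stabilizer of $Y_i$ contains an element, given by a bounded loop at $y_i$, that has translation length at least $1$ and whose attracting fixed point is a definite visual distance from the fixed points of $\alpha$, as seen from $y_i$. Let $p_i(\lambda)$ be this fixed point for $\rho_\lambda$.

In the normalization of their common block, join $p_i(x)$ to $p_{i+1}(x)$ by a bounded path on the sphere that stays a definite distance from the zeros of $X_x$. If $\delta$ is small, integrating the 1-form dual to $X_\lambda$ along nearby paths gives a bounded holomorphic function $\sigma_i$ on $\ball(x,r_{j-1})$ with
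$$p_{i+1}(\lambda)=\exp(\sigma_i(\lambda)X_\lambda)\,p_i(\lambda).$$
This relation is invariant under conjugation. So the point $p'(\lambda)=\rho_\lambda(\alpha)^{-k}p_h(\lambda)$ satisfies
$$p'(\lambda)=\exp(\sigma(\lambda)X_\lambda)\,p_1(\lambda),\qquad\sigma=\sigma_1+\dots+\sigma_{h-1}-k,$$
and $|\sigma(\lambda)-\sigma(x)|\le Che_1$.

At $\lambda=x$ the same argument applies across the last strip, and gives $p'(x)=\exp(z_0X_x)p_1(x)$ with $z_0$ bounded. The flow of $X_x$ has period $\omega$, so
$$\sigma(x)=z_0+m\omega$$
for an integer $m$. Imaginary parts give $|m|\Im\omega\le Ch$, so $m$ is bounded by Lemma~\ref{area}. Then $|k|\le C|\omega|$. The path through $y_1,\dots,y_h$, followed by $k$ turns around $\alpha$, proves the last assertion of the lemma.

\ital{Closing the tube.} Put $z(\lambda)=\sigma(\lambda)-m\,\omega_j(\lambda)$. Then $p'(\lambda)=\exp(z(\lambda)X_\lambda)p_1(\lambda)$, and by (\ref{omega}),
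$$|z(\lambda)-z_0|\le Ce(\lambda).$$
Place $y_1$ at the origin. Conjugate $\rho_\lambda$ so that the generators of the stabilizer of $Y_1$ are within $Ce_1$ of their values at $x$. Then the pair $(X_\lambda,p'(\lambda))$ is within $Ce(\lambda)$ of $(X_x,p'(x))$.

The normalization of the earlier block containing $Y_h$ gives an isometry $A$ that conjugates the generators of the stabilizer of $Y_h$, based at $\alpha^{-k}y_h$, to within $Ce_1$ of their values at $x$. So $A$ also carries $(X_\lambda,p'(\lambda))$ to within $Ce_1$ of $(X_x,p'(x))$. A M\"obius transformation is determined smoothly by what it does to a Killing field and to a point where the field is nonzero, since these data determine its 2-jet at the point. Hence $A$ is within $Ce(\lambda)$ of the identity.

If $W_j$ is a four-holed sphere, the two stabilizers generate the image of $\pi_1(B_j)$, and we are done. If $W_j$ is a one-holed torus, the remaining generator is an element $u$ taking $Y_1$ to $Y_h$. We may then take $A=\rho_x(u)\rho_\lambda(u)^{-1}$, so $\rho_\lambda(u)$ is within $Ce(\lambda)$ of $\rho_x(u)$. \qed

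\begin{cor}
There are uniform $c_1\in(0,1)$ and $C_1$ such that $\Delta_j\le C_1\kappa_j$ for all $j\ge1$, and $\Delta_1+\dots+\Delta_n\ge c_1T_n$ for all large $n$.
\label{drops}
\end{cor}

\bold{Proof:} The curve $\alpha_j$ is a bounded word in an earlier block, so $t_j$ is bounded on $\ball(x,r_{j-1})$. By the Schwarz lemma and Lemma~\ref{area}, $e(\lambda)\le C|\omega_j|^3|\lambda-x|/r_{j-1}$. Lemma~\ref{step} then gives $r_j\ge c\,r_{j-1}|\omega_j|^{-3}$.

Cauchy's estimate gives $H_n\le C_x(1+n\,r_n^{-2})H_0$. By Proposition~\ref{growth},
$$2D\log(1/r_n)\ge cT_n-D\log n-C_x,$$
and $T_n\ge n$. \qed

Traces in a new block stay bounded well beyond its own scale, provided the recent costs are bounded.

\begin{lem}
Given $k$ and $K'$ there is a $C'$, depending only on these and on uniform constants, with the following property. Suppose $n>k$ and $\kappa_j\le K'$ for $n-k<j\le n$. Then for each $\lambda\in\ball(x,r_{n-k})$, the $\rho_\lambda$-images of the generators of $\pi_1(B_n)$ are simultaneously conjugate to matrices of norm at most $C'$.
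\label{words}
\end{lem}

\bold{Proof:} The block $B_j$ deformation retracts, with bounded tracks, to its lower gluing pants together with the annulus it shares with the tube of $\alpha_j$. Apply this and the last assertion of Lemma~\ref{step} for $j=n,\dots,n-k+1$. We find that the generators are simultaneously conjugate to based loops in $\bigcup_{i\le n-k}B_i$, of length bounded in terms of $k$ and $K'$.

For $\lambda\in\ball(x,r_{n-k})$, each of these blocks has bounded generators in its normalization. The normalizations of two adjacent blocks differ by a bounded isometry, because in both the common pants group lies in a fixed compact set of irreducible representations. So the $\rho_\lambda$-holonomy of a loop in these blocks is bounded in terms of its length. \qed

\section{Holes and strips}
\label{section:holes}

Let $K$ be a large constant, to be fixed in section~\ref{section:proof}. Call step $j$ {\em twisting} if
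$$\kappa_j>K,\qquad h_j<\kappa_j^2,\qquad\Delta_j\ge\tfrac12c_1\kappa_j.$$
Put $c_2=c_1/(8C_1)$. We say that $n$ is of {\em twisting type} if the twisting steps $j\le n$ have total cost at least $c_2T_n$, and of {\em bounded type} otherwise.

\bold{Holes.} Bounded type produces many balls that miss $\calD$.

\begin{prop}
There are $R,\tau,\nu>0$, depending only on $K$ and on uniform constants, with the following property. For every large $n$ of bounded type there are at least $\nu T_n$ indices $i\le n$ such that $\Delta_i\ge c_1/8$ and $\ball(x,2Rr_i)$ contains a ball of radius $\tau r_i$ disjoint from $\calD$.
\label{holes}
\end{prop}

\bold{Proof:} Put $\Delta'_j=\Delta_j$ if $\kappa_j\le K$, and $\Delta_j'=0$ otherwise. A step with $\kappa_j>K$ and $h_j\ge\kappa_j^2$ has $\kappa_j\le h_j/K$. So these steps have total cost at most $7n/K\le c_2T_n$, for $K$ and $n$ large. The twisting steps also have total cost at most $c_2T_n$. Every other step with $\kappa_j>K$ has $\Delta_j<c_1\kappa_j/2$. By Corollary~\ref{drops},
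$$\sum_{j=1}^n\Delta_j'\ge\big(c_1-\tfrac12c_1-2c_2C_1\big)T_n=\tfrac14c_1T_n.$$
The partial sums of $\Delta_j'-c_1\kappa_j/8$ thus reach $c_1T_n/8$, with increments at most $C_1K$. So they attain a new strict maximum at no fewer than $c_1T_n/(8C_1K)$ indices $i\le n$. At such an index, for every $k\le i$,
$$C_1Kk\ \ge\sum_{i-k<j\le i}\Delta_j'\ >\ \frac{c_1}8\sum_{i-k<j\le i}\kappa_j.$$
Hence $\kappa_i\le K$ and $\Delta_i\ge c_1/8$. Also $r_{i-k}\ge e^{c_1k/8}r_i$, and the last $k$ costs are at most $8C_1Kk/c_1$.

Since $\Delta_i>0$, one of the inequalities (\ref{radius}) for the block $B_i$ is an equality somewhere on $\ball(x,r_i)$. So there is a bounded word $g$ in the generators of $\pi_1(B_i)$ whose trace $f$ differs from $f(x)$ by at least $ce^{-3K}$ somewhere on that ball. The value $f(x)$ is bounded. If $f$ omitted $0$ and $1$ on $\ball(x,Rr_i)$, then Schottky's theorem and the Schwarz lemma, applied on complex lines through $x$, would give $|f-f(x)|\le C/R$ on $\ball(x,r_i)$. Choose $R$, depending on $K$, so large that this is impossible. Then choose $k$ with $e^{c_1k/8}\ge2R$, and discard the indices $i\le k$.

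Now $f(\lambda_1)\in\{0,1\}$ for some $\lambda_1\in\ball(x,Rr_i)$. By Lemma~\ref{words}, at each point of $\ball(x,2Rr_i)$ the generators of $\pi_1(B_i)$ are conjugate to matrices bounded in terms of $K$. In particular $f$ is bounded there. A matrix of trace $0$ or $1$ has sixth power $\pm I$. So by Cauchy's estimate, if $\tau$ is small and $\lambda\in\ball(\lambda_1,\tau r_i)$, then $\rho_\lambda(g^6)$ is as close to $\pm I$ as we please, in the same conjugate.

The element $g$ is nontrivial, as $f$ is not constant, and the image of $\pi_1(B_i)$ in $G$ is non-abelian. So some generator $g'$ does not commute with $g$. If $\lambda$ were in $\calD$, then $\rho_\lambda(g^6)$ and $\rho_\lambda(g')$ would generate a non-elementary discrete group, contrary to J\o rgensen's inequality. \qed

\bold{Strips.} At a twisting step $\Im\omega_j\le C\kappa_j^2$, by Lemma~\ref{area}. We show that over a long range of scales the function $\omega_j(\lambda)$ varies by much more than this, and does so at a polynomial rate. Put $\xi=c_1/64$ and
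$$O_j(r)=\max_{\lambda\in\ball(x,r)}|\omega_j(\lambda)-\omega_j|.$$

\begin{prop}
Suppose $K$ is large and step $j$ is twisting. Then the interval $I_j=[\,r_je^{\xi\kappa_j},\,r_je^{2\xi\kappa_j}]$ lies in $(r_j,r_{j-1})$. For $r\in I_j$, the function $\omega_j(\lambda)$ is holomorphic on $\ball(x,r)$, and
$$c\,e^{\xi\kappa_j}\le O_j(r)\le Ce^{\kappa_j/2}.$$
If also $6r\in I_j$, then $O_j(6r)\le C\,O_j(r)$.
\label{strips}
\end{prop}

\bold{Proof:} Let $\mu(s)$ be the logarithm of the maximum of $|\omega_j|^3|t_j-t_j(x)|$ on $\ball(x,e^s)$. By the three circles theorem and the Schwarz lemma, $\mu$ is convex with slope at least $1$.

Since $\Delta_j>0$, Lemma~\ref{step} shows that $e(\lambda)\ge c$ somewhere on $\ball(x,r_j)$. On this ball the first term of $e(\lambda)$ is at most $\kappa_j^2e^{-c_1\kappa_j/2}$, which is small. Together with (\ref{radius}), this gives $\mu(\log r_j)=O(1)$. On the other hand $\mu(\log r_{j-1})\le3\kappa_j+O(1)$. By convexity, on the lower half of $[\log r_j,\log r_{j-1}]$ the slope of $\mu$ is at most
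$$\frac{3\kappa_j+O(1)}{\Delta_j/2}\le\frac{16}{c_1}=\frac1{4\xi}.$$
This half contains $\log I_j$. So on $\log I_j$ we have $\xi\kappa_j-O(1)\le\mu\le\kappa_j/2+O(1)$. In particular $|t_j-t_j(x)|\le C|\omega_j|^{-5/2}$ on the corresponding balls, so (\ref{omega}) applies. All the assertions follow. \qed

\section{Proof of the main theorem}
\label{section:proof}

We first turn the two alternatives into a dimension bound. An {\em $L$-adic grid} in $\cx^D=\reals^{2D}$ is a nested sequence of partitions into congruent half-open cubes, in which each cube has $L^{2D}$ children. Let $Q_k(x)$ be the cube of level $k$ that contains $x$.

\begin{lem}
Let $w\ge0$ be a function on the cubes of an $L$-adic grid whose average over the children of any cube is at most $1$. Then the set of $x$ such that $\prod_{k=1}^nw(Q_k(x))\ge e^{\sigma n}$ for infinitely many $n$ has Hausdorff dimension at most $2D-\sigma/\log L$.
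\label{weights}
\end{lem}

\bold{Proof:} Within a cube of level $0$ the product has average at most $1$. So it is at least $e^{\sigma n}$ on at most $L^{2Dn}e^{-\sigma n}$ cubes of level $n$. Cover the set by these cubes, over all large $n$. \qed

\bold{Proof:} {\em (of Theorem~\ref{family}).} For each admissible $x$ choose a block decomposition of a degenerate end. Let $Z_{\rm tw}$ be the set of $x$ for which infinitely many $n$ are of twisting type, and let $Z_{\rm bd}$ be the set of remaining admissible parameters. We bound the dimension of $Z_{\rm tw}$ first, since this determines $K$.

\ital{Active curves.} Use the standard $L$-adic grid. The integer $L$ will be chosen below, and $K$ will be large in terms of $L$. Let $Q$ be a cube with center $q$ and diameter $\varrho$. Call a primitive conjugacy class $g$ in $G$, taken up to inversion, {\em active} on $Q$ if $2\pi i/\ell_g$ has a holomorphic branch $\omega$ on $\ball(q,2\varrho)$ such that
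$$|\omega(q)|\ge\tfrac14e^K,\qquad o(1)\ge|\omega(q)|^{\xi/2},\qquad o(2)\le\min\big(C_2\,o(1),\ \tfrac12|\omega(q)|\big).$$
Here $o(t)$ is the maximum of $|\omega-\omega(q)|$ on $\ball(q,t\varrho)$, and $C_2$ is a uniform constant. This notion depends only on the family and the cube.

Suppose that step $j$ for $x$ is twisting, that $x\in Q$, and that $\varrho/2$ and $3\varrho$ lie in $I_j$. For $\omega=\omega_j(\lambda)$ we have $o(1)\ge O_j(\varrho/2)/2$ and $o(2)\le2O_j(3\varrho)$. So by Proposition~\ref{strips}, for a suitable $C_2$ and large $K$, the curve $\alpha_j$ is active on $Q$ and
\begin{equation}
|\Im\omega(x)|\le|\omega(q)|^{\xi/4}.
\label{thin}
\end{equation}
Call the level of such a cube a {\em twisting level} for $x$.

The intervals $I_j$ are disjoint, and each gives at least $\xi\kappa_j/(2\log L)$ twisting levels. Let $n$ be large and of twisting type. By Corollary~\ref{drops}, the levels coming from steps $j\le n$ are all at most $n'=\lceil2C_1T_n/\log L\rceil$. Hence at least $2\xi_0n'$ of the levels up to $n'$ are twisting, where $\xi_0=\xi c_2/(10C_1)$. This constant does not depend on $L$ or $K$.

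\ital{Few curves are active.} Let $x$ be admissible, and suppose $g$ is active on $Q_k(x)$ for some $k\le n'$. Then $g$ is a short geodesic in $M$, and Cauchy's estimate gives $|d\ell_g|\le CL^{n'}$ at $x$. If $g$ is active at two levels $k<k'$, the Schwarz lemma bounds $o(1)$ at level $k'$ by $8|\omega_g|L^{k-k'}$. Since $o(1)\ge1$, the class $g$ is active at no more than
$$1+\frac{\log(8|\omega_g|)}{\log L}\le\frac{3\log|\omega_g|}{\log L}$$
levels. By Proposition~\ref{count}, for large $n'$,
$$\sum_{k\le n'}\#\{g\text{ active on }Q_k(x)\}\le C_3n',$$
where $C_3$ is uniform and does not depend on $L$ or $K$. Put $J=C_3/\xi_0$. Then at most $\xi_0n'$ of these cubes have more than $J$ active classes.

\ital{The dimension of $Z_{\rm tw}$.} If a cube $Q$ has at most $J$ active classes, {\em mark} each child of $Q$ that contains a point where $|\Im\omega|\le|\omega(q)|^{\xi/4}$ for one of them. We claim that $L$, and then $K$, can be chosen so that the proportion of marked children is always at most $p=\xi_0/4$.

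Indeed, the functions $f(z)=(\omega(q+\varrho z)-\omega(q))/o(1)$ lie in a compact family of non-constant holomorphic functions on $|z|<2$. So the measure of the set where $|z|\le1/2$ and $\Im f$ is within $t$ of a given value tends to zero with $t$, uniformly in $f$ and in the value. These functions are uniformly Lipschitz on $|z|\le1/2$. So the children marked by one class lie in such a set with $t=Ce^{-\xi K/4}+C/L$. The claim follows. We now fix $L$ and $K$, which are uniform.

Give marked cubes the weight $2/(1+p)$ and all others the weight $1/(1+p)$. For $x\in Z_{\rm tw}$ there are infinitely many $n'$ for which at least $\xi_0n'$ of the levels $k\le n'$ are twisting and have at most $J$ active classes. At these levels $Q_{k+1}(x)$ is marked, by (\ref{thin}). Since $\xi_0\log2-p>\xi_0/4$, Lemma~\ref{weights} gives
$$\dim Z_{\rm tw}\le2D-\frac{\xi_0}{4\log L}.$$

\ital{The dimension of $Z_{\rm bd}$.} Let $L'\equiv1\pmod{2D+1}$ be large. Translate the standard $L'$-adic grid by the multiples of $(1,\dots,1)/(2D+1)$, and dilate the results by the powers of $2$ up to $L'$. In one of these finitely many grids, any given small ball lies in a cube of side at most $8(2D+1)$ times its radius. To see this, choose the side to be at least $4(2D+1)$ times the radius; then in each of the $2D$ coordinates the ball meets a face of at most one of the $2D+1$ translates.

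Call a cube {\em porous} if one of its children misses $\calD$. Choose $L'$ large in terms of $R/\tau$. Then each index $i$ of Proposition~\ref{holes} gives a porous cube that contains $x$ and has side comparable to $r_i$. Only boundedly many indices give the same cube, because $\Delta_i\ge c_1/8$. These cubes have level at most $CT_n$. So for each $x\in Z_{\rm bd}$, in one of the grids, a definite proportion of $Q_1(x),\dots,Q_{n'}(x)$ are porous for infinitely many $n'$.

Give a child of a porous cube the weight $0$ if it misses $\calD$, and the weight $(1-L'^{-2D})^{-1}$ otherwise. Give all other cubes the weight $1$. Since $x\in\calD$, Lemma~\ref{weights} shows that $\dim Z_{\rm bd}\le2D-c$. \qed

It remains to check admissibility in the two cases of interest.

\bold{Proof:} {\em (of Theorem~\ref{main}).} A representation with a parabolic not coming from $P$ has more than $a$ rank-one cusps. By Theorem~\ref{smooth}, such representations lie in countably many complex manifolds of dimension less than $D$.

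The remaining points of $AH(N,P)$ are covered by countably many $D$-dimensional charts of $X(N,P)$. Over each chart we may choose a holomorphic family of representations, and lift it to $\SL_2(\cx)$ by \cite{Cu}. Let $x$ be a geometrically infinite parameter whose parabolics are exactly those of $P$.

Suppose $v$ is represented by a closed form $\eta$ that is $L^2$ deep in the cusps. Let $g$ be parabolic, with Killing field $X$. The derivative of $\tr g$ along $v$ is a multiple of the period of the closed scalar form $\langle\eta,X\rangle$ around $g$. At depth $t$ in the cusp, both $|X|$ and the length of the horocyclic loops are at most a constant times $e^{-t}$. Averaging over such loops in a region of volume comparable to $e^{-2t}$ bounds the period by a constant times $e^{-t}$. So the period vanishes, and $v$ is tangent to $X(N,P)$ by Theorem~\ref{smooth}. Thus $x$ is admissible. Theorem~\ref{family} applies, with $D\le3|\chi(N)|$. \qed

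\bold{Proof:} {\em (of Theorem~\ref{bers}).} Let $\rho_\lambda$ be the holonomy of the projective structure on the given surface $S$ with Schwarzian derivative $\lambda\in\cx^{3g-3}$. This family is an immersion into the character variety; see \cite{Du}. Boundary points with parabolics lie in countably many proper analytic subsets. At any other boundary point $x$, the manifold $M$ has one degenerate end, and one geometrically finite end $E_0$ that faces the given surface \cite{Be}.

Let $V\subset H^1(M;\g)=H^1(S;\g)$ be the space of classes with a representative that is $L^2$ on $E_0$. Foliate $E_0$ by the surfaces $S_t$ at distance $t$ from the convex core. For two such representatives, $\int_{S_t}\langle\eta\wedge\eta'\rangle$ is independent of $t$ and integrable in $t$, so it is zero. Thus $V$ is isotropic for the cup product, and $\dim V\le3g-3$.

The derivative of the family in the direction of a quadratic differential $\varphi$ is a constant multiple of the class of
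$$\varphi(w)\,dw\otimes(z-w)^2\partial_z,$$
where $w$ is the coordinate on the domain of discontinuity. Pull this form back to $E_0$ along the normals to the surfaces $S_t$. Its norm on $S_t$ is at most $C_xe^{-2t}\|\varphi\|$, while $S_t$ has area at most $C_xe^{2t}$. So its class lies in $V$. By dimension $T=V$, and $x$ is admissible. Theorem~\ref{family} completes the proof. \qed

\end{document}
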